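\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
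\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\hmu}{\widehat{\mu}}

\begin{document}

\title[Non-vanishing of Gopakumar--Vafa invariants]{The Non-vanishing of Gopakumar--Vafa Invariants and the Castelnuovo Bound for Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Calabi--Yau threefold has infinitely many non-zero Gopakumar--Vafa invariants, and that their curve classes span the second rational homology group. The genera which occur obey a quadratic Castelnuovo bound, whose leading coefficient is attained along an arithmetic progression of curve classes. We work with Donaldson--Thomas invariants of two-dimensional sheaves. The proofs combine an induction on the degree of the supporting surface with a wall-crossing formula, which requires only a weak Bogomolov--Gieseker inequality.
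\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Calabi--Yau threefold, by which we mean a smooth complex projective threefold with $K_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. The \emph{Gopakumar--Vafa invariants} $n_{g,\beta}$ \cite{GV} are virtual counts of curves of genus $g$ and class $\beta\neq0$ in $X$, and carry the same information as its Gromov--Witten theory in positive degree. They are integers \cite{IP}, and for fixed $\beta$ they vanish in large genus \cite{DIW}. They have been computed in many examples. However, as far as we know, it has remained open whether an \emph{arbitrary} Calabi--Yau threefold has even one non-zero invariant.

\subsection{Results}

We answer this question, with no hypothesis on the Picard rank or on the fundamental group.

\begin{maintheorem}[Theorems \ref{thm:castelnuovo} and \ref{thm:span}]\label{A}
Every Calabi--Yau threefold $X$ has infinitely many non-zero Gopakumar--Vafa invariants. The classes $\beta$ such that $n_{g,\beta}\neq0$ for some $g$ span $H_2(X,\QQ)$.
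\end{maintheorem}

The first assertion comes from a calculation at the edge of the range of possible genera.

\begin{maintheorem}[Theorem \ref{thm:castelnuovo}]\label{B}
Let $H$ be very ample. There is a non-zero effective divisor $D$, of degree $\delta=H^2\cdot D$, with the following properties.
\begin{enumerate}
\item There is a constant $C$ such that $n_{g,\beta}=0$ whenever
\[
g>\frac{(H\cdot\beta)^2}{2\delta}+C\,H\cdot\beta .
\]
\item There are a class $\beta_0$, a non-zero rational number $J$, and quadratic polynomials $g(k)$ and $p(k)$ with leading coefficient $\delta/2$, such that for all $k\gg0$ the class $\beta_k=\beta_0+kH\cdot D$ satisfies
\[
n_{g(k),\beta_k}=\pm J\,p(k),\qquad n_{g,\beta_k}=0\ \text{ for } g>g(k).
\]
\end{enumerate}
\end{maintheorem}

The integer $\delta$ is the least degree of a class of two-dimensional sheaves whose Donaldson--Thomas invariant is non-zero, and $J$ is one of these invariants. We show in Theorem \ref{thm:surfaces} that such a class exists. We then pass from surfaces to curves by a wall-crossing formula, Theorem \ref{thm:wall}. Both steps rest on the following inequality, whose notation is explained in Sections \ref{sec:invariants} and \ref{sec:BG}.

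\begin{maintheorem}[Theorem \ref{thm:BG}]\label{C}
There is a constant $C_0$, depending only on $(X,H)$, such that for $\alpha\geq1$ every $\nu_{b,\alpha}$-semistable object $E$ of slope zero satisfies
\[
\ch_3^b(E)\leq\frac{\alpha^2}{6}\,c_b(E)+C_0\big(\Delta(E)+\rho(E)^2\big).
\]
\end{maintheorem}

\subsection{Motivation}

Since $X$ is projective it contains many curves, but this says little about its invariants. Families of curves are counted with signs, and a family parametrised by an elliptic curve counts for nothing. Non-vanishing is what forces curves to persist under deformation. For example, Theorem \ref{A} and Gromov compactness show that for \emph{every} almost complex structure tamed by a K\"ahler form on $X$, the classes of pseudoholomorphic curves span $H_2(X,\QQ)$.

Earlier non-vanishing results start from some special geometry, such as a mirror construction or a birational contraction \cite{Wilson}. A general statement is expected from physics. The weak gravity conjecture predicts infinite towers of BPS states in the movable curve classes, and this has been tested against Gopakumar--Vafa invariants in examples \cite{AHR}. In Picard rank one, Theorem \ref{B} produces such a tower, if invariants of all genera are allowed.

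\subsection{The role of two-dimensional sheaves}

Castelnuovo bounds supply boundary conditions in higher genus calculations \cite{KKV,HKQ}. For the quintic, Liu and Ruan \cite{LR} proved the expected bound and computed the invariants on its boundary. Genus bounds for curves on more general threefolds are obtained in \cite{Liu,DRS,LLPZ}.

An upper bound does not give non-vanishing, even if it is attained by actual curves. Curves of very large genus lie on surfaces of very small degree. On an arbitrary threefold we know almost nothing about those surfaces, and their contributions may cancel. Surfaces of large degree are well behaved, but the curves on them share their numerical invariants with curves on smaller surfaces. We get around this by working in the least degree in which cancellation fails.

\subsection{Wall-crossing and the Bogomolov--Gieseker inequality}

The relation between curves and two-dimensional sheaves goes back to Denef and Moore \cite{DM}. It was developed by Toda \cite{Toda} and by Feyzbakhsh and Thomas \cite{FTS,FT0,FT1}, and made explicit in Picard rank one in \cite{AFKPS}. These are the works closest to ours. In particular, Theorem \ref{thm:surfaces} is the case $\beta=0$ of a description given in \cite{FTS}, and the wall which we cross in Section \ref{sec:wall} is the Joyce--Song wall of \cite{FT1,AFKPS} in dual form.

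Those theorems assume versions of the inequality conjectured by Bayer, Macr\`i and Toda \cite{BMT}, which in its original form fails on some Calabi--Yau threefolds \cite{MS}. Generalised inequalities have recently been proved by Li, Liu, Perry and Zhao \cite{LLPZ} using the Frobenius morphism. We do not use their results, and do not claim to improve on them. We include Theorem \ref{C} because this crude form is sufficient, and has a short proof in characteristic zero.

\subsection{Future directions}

\subsubsection{Fixed genus}
The invariants in Theorem \ref{B} have unbounded genus. Our argument gives no non-vanishing in any prescribed genus, and so it does not produce rational curves.

\subsubsection{Movable classes}
In higher Picard rank one expects non-zero invariants on every rational ray in the interior of the movable cone. We do not prove this. The difficulty is that we have no control over the direction of the divisor $D$.

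\section{Curve counts and sheaf counts}\label{sec:invariants}

We begin by fixing notation and stating the results on enumerative invariants that we use.

\begin{notation}
Fix a very ample divisor $H$ and put $h=H^3$. A \emph{class} is an element of the numerical Grothendieck group, identified with its Chern character. For $b\in\RR$ put $\ch^b=e^{-bH}\ch$ and
\[
\rho=h\ch_0,\qquad c_b=H^2\cdot\ch_1^b,\qquad e_b=H\cdot\ch_2^b,\qquad \Delta=c_b^2-2\rho e_b .
\]
The numbers $c_0$, $2e_0$ and $\Delta$ are integers, and $\Delta$ does not depend on $b$. A torsion-free sheaf has slope $\mu=c_0/\rho$. A class is \emph{two-dimensional} if $\rho=0$ and $c_0>0$. It then has degree $\deg=c_0$ and slope $\hmu=e_0/c_0$. Semistability for $\hmu$ is understood to include purity, and it is implied by Gieseker semistability. We write $\tau$ for the number of numerically trivial line bundles, which is finite.
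\end{notation}

Let $G$ be a $\mu$-semistable torsion-free sheaf and put $\ch_1^\perp=\ch_1-(c_0/h)H$. The Hodge index theorem and Bogomolov's inequality give
\begin{equation}\label{eq:bogomolov}
0\leq -h\,H\cdot\ch_1^\perp(G)^2\leq\Delta(G).
\end{equation}
A torsion-free sheaf of rank one has the form $L\otimes\cI_Z$ with $\dim Z\leq1$. Its class is $e^{L}(1,0,-\beta,-\chi)$, where $\beta=[Z]$ and $\chi=\chi(\cO_Z)$. Since $e_0=H\cdot L^2/2-H\cdot\beta$, the Hodge index theorem shows that
\begin{equation}\label{eq:hodge}
c_0=0\ \text{ and }\ e_0\geq0\quad\Longrightarrow\quad L\equiv0\ \text{ and }\ Z\text{ is finite}.
\end{equation}

\subsection{Gopakumar--Vafa invariants}

We take curve classes modulo torsion, summing invariants over their lifts to $H_2(X,\ZZ)$. The $n_{g,\beta}$ are defined from the Gromov--Witten invariants $N_{g,\beta}$ by
\[
\sum_{g,\,\beta\neq0}N_{g,\beta}u^{2g-2}t^\beta=\sum_{g,\,\beta\neq0}n_{g,\beta}\sum_{r\geq1}\frac1r\Big(2\sin\frac{ru}{2}\Big)^{2g-2}t^{r\beta}.
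\]
Let $I_{\chi,\beta}$ be the Donaldson--Thomas invariant of the Hilbert scheme of subschemes with invariants $(\beta,\chi)$. For fixed $\beta$ this scheme is empty if $\chi\ll0$. Define Laurent series in $y$ by
\[
P_\beta(y)=\frac{\sum_\chi I_{\chi,\beta}(-y)^\chi}{\sum_\chi I_{\chi,0}(-y)^\chi},\qquad
L_\beta(y)=\sum_{g\geq0}n_{g,\beta}\,(2-y-y^{-1})^{g-1}.
\]
The denominator of $P_\beta$ is a power series with constant term $1$. The sum defining $L_\beta$ is finite by \cite{DIW}. If $g$ is the largest genus occurring in it, the lowest term of $L_\beta$ is $\pm n_{g,\beta}y^{1-g}$. Pardon's proof of the conjecture of \cite{MNOP} for stable pairs, together with the comparison of stable pairs and ideal sheaves, gives the following.

\begin{theorem}[\cite{Pardon,Bridgeland}]\label{thm:MNOP}
We have
\[
1+\sum_{\beta\neq0}P_\beta(y)t^\beta=\exp\Big(\sum_{\beta\neq0}\sum_{r\geq1}\frac1rL_\beta(y^r)\,t^{r\beta}\Big).
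\]
\end{theorem}

\subsection{Joyce--Song invariants}

We use the Hall algebra of stack functions on the moduli stack of coherent sheaves \cite[Section 3]{JS}. It is graded by classes, and every bounded constructible set of sheaves has a characteristic element. The product $\mathsf a*\mathsf b$ parametrises extensions with subsheaf from $\mathsf a$ and quotient from $\mathsf b$.

Let $1^{ss}(v)$ be the characteristic element of the Gieseker semistable sheaves of class $v$. Elements $\epsilon(v)$ are defined by
\[
1+\sum_v1^{ss}(v)=\exp\Big(\sum_v\epsilon(v)\Big),
\]
where $v$ runs over the classes with any one fixed reduced Hilbert polynomial.

\begin{theorem}[{\cite[Theorems 3.11 and 5.14]{JS}}]\label{thm:JS}
The $\epsilon(v)$ lie in a Lie subalgebra of the Hall algebra. This subalgebra has a graded homomorphism $\Psi$ to the Lie algebra with basis $\lambda^v$ and bracket
\[
[\lambda^u,\lambda^v]=(-1)^{\chi(u,v)}\chi(u,v)\lambda^{u+v}.
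\]
Write $\Psi(\epsilon(v))=-J(v)\lambda^v$, with $J(v)\in\QQ$. If all semistable sheaves of class $v$ are stable, then $J(v)$ is the Behrend-weighted Euler characteristic of their moduli space.
\end{theorem}

The number $J(v)$ is unchanged by twisting with $\cO_X(1)$, and vanishes if there is no semistable sheaf of class $v$. In rank one we have
\begin{equation}\label{eq:rankone}
J\big(e^L(1,0,-\beta,-\chi)\big)=\tau I_{\chi,\beta}.
\end{equation}

\section{A weak Bogomolov--Gieseker inequality}\label{sec:BG}

In this section we prove Theorem \ref{C}. We first treat $\alpha=1$, by bounding an Euler characteristic, and then deform to larger $\alpha$. This outline follows \cite{Macri,BMS}.

\subsection{Tilt stability}

Let $\cA_b$ be the abelian category of complexes $E$ with cohomology in degrees $-1$ and $0$, such that $\cH^{-1}(E)$ is torsion-free with Harder--Narasimhan slopes at most $b$, and the torsion-free part of $\cH^0(E)$ has slopes greater than $b$. We have $c_b\geq0$ on $\cA_b$. For $\alpha>0$ put
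\[
\nu_{b,\alpha}=\frac{e_b-\alpha^2\rho/2}{c_b},
\]
with value $+\infty$ when $c_b=0$. An object $E$ is \emph{semistable} if $\nu_{b,\alpha}(A)\leq\nu_{b,\alpha}(E/A)$ for all non-zero proper subobjects $A$. If $E$ is semistable of slope zero, then its non-zero subobjects have $c_b>0$ and $e_b\leq\alpha^2\rho/2$, while its quotients have $e_b\geq\alpha^2\rho/2$. A subobject $A$ of a sheaf $E$ is a sheaf, and the kernel of the map of sheaves $A\to E$ is $\cH^{-1}(E/A)$.

We use the following facts; see \cite{BMT}, \cite[Section 3 and Appendix B]{BMS} and \cite[Section 1]{FT0}.
\begin{enumerate}
\item[(T1)] Harder--Narasimhan filtrations exist, and semistable objects have $\Delta\geq0$.
\item[(T2)] Whichever of $\cO_X(t)$ and $\cO_X(t)[1]$ lies in $\cA_b$ is semistable.
\item[(T3)] Let $E$ be semistable of slope zero at some point. On the curve $\{\nu_{b,\alpha}(E)=0,\ c_b(E)>0\}$, which is parametrised by $\alpha>0$, the locus where $E$ is semistable is closed. At a boundary point of this locus there is an exact sequence $0\to A\to E\to B\to0$ of semistable objects of slope zero, where $(\rho,c_0,e_0)(A)$ is not proportional to $(\rho,c_0,e_0)(E)$.
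\end{enumerate}
For a semistable object, (T1) gives
\begin{equation}\label{eq:rankbound}
\begin{aligned}
&\Delta=c_b^2-\alpha^2\rho^2\ \text{ and }\ c_b\geq\alpha|\rho| &&\text{if }\nu_{b,\alpha}=0,\\
&c_b>\alpha\rho &&\text{if it is a sheaf with }\rho>0\text{ and }\nu_{b,\alpha}>0.
\end{aligned}
\end{equation}

\subsection{Restriction to a hyperplane section}

In the rest of this section, implied constants depend only on $(X,H)$. For a $\mu$-semistable torsion-free sheaf put
\[
\|G\|=\rho(1+\mu^2)+\Delta/\rho .
\]
We use the same notation on hyperplane sections, lowering the powers of $H$ in $c_0$ and $e_0$.

\begin{lemma}\label{lem:torsionfree}
Let $G$ be a $\mu$-semistable torsion-free sheaf on $X$ and let $S\in|H|$ be general. Then $h^i(G|_S(t))=O(\|G\|)$ for all $i$ and all $|t|\leq2$.
\end{lemma}

\begin{proof}
Let $G_a$ be the Harder--Narasimhan factors of $G|_S$. Langer's restriction theorem \cite[Theorem 3.1]{Langer}, combined with the Hodge index theorem, states that
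\[
\sum_a\rho(G_a)\big(\mu(G_a)-\mu(G)\big)^2\leq\Delta(G)/\rho(G).
\]
Since $\Delta/\rho=\rho\mu^2-2e_0$ and $e_0$ is additive, we obtain $\sum_a\|G_a\|\leq3\|G\|$. Apply the same theorem to each $G_a$ and a general curve $\Gamma\in|\cO_S(1)|$. This filters $G|_\Gamma$ by semistable bundles, whose invariants satisfy $\sum_j\rho_j(1+\mu_j^2)\leq3\|G\|$.

A semistable bundle on $\Gamma$ has no sections if its degree is negative, and otherwise $h^0$ is at most its rank plus its degree. Moreover, any torsion-free sheaf $G'$ on $S$ satisfies $h^0(G')\leq\sum_{j\geq0}h^0(G'|_\Gamma(-j))$. We apply this to $G|_S(t)$ and to $(G|_S)^\vee(1-t)$. As $K_S=\cO_S(1)$, this bounds $h^0$ and $h^2$. Finally, Riemann--Roch gives $\chi(G|_S(t))=O(\rho+|c_0|+|e_0|)=O(\|G\|)$, which bounds $h^1$.
\end{proof}

\begin{lemma}\label{lem:torsion}
Let $F$ be a $\hmu$-semistable sheaf of degree $\delta$ and let $S\in|H|$ be general. Then for $|t|\leq2$,
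\[
h^1(F|_S(t))\leq\delta\max\{0,-\hmu(F)\}+5\delta^2 .
\]
\end{lemma}

\begin{proof}
We use the projection method of Le Potier and Simpson \cite[Section 3.3]{HL}. Three general sections of $\cO_X(1)$ give a finite morphism $\pi$ from the schematic support of $F$ to $\PP^2$. Comparing Hilbert polynomials, $\pi_*F$ is torsion-free of rank $\delta$ and slope $\hmu(F)-3/2$.

Consecutive Harder--Narasimhan slopes of $\pi_*F$ differ by at most $1$. Indeed, if $G\subset\pi_*F$ is a step of the filtration with a larger gap, then $\Hom(G,(\pi_*F/G)(1))=0$. Hence multiplication by any section of $\cO_X(1)$ sends $G$ into $G(1)$. As $H$ is very ample, $G$ then comes from a subsheaf of $F$, which contradicts semistability.

By the Grauert--M\"ulich theorem \cite[Theorem 3.0.1]{HL}, consecutive degrees in the generic splitting type of a semistable sheaf on $\PP^2$ also differ by at most $1$. So $\pi_*F$ restricts to a general line as $\bigoplus_{i=1}^\delta\cO(a_i)$, with $a_i\geq\hmu(F)-3/2-2\delta$. The result follows from $h^1(F|_S(t))=\sum_i\max\{0,-a_i-t-1\}$.
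\end{proof}

\subsection{The inequality}

\begin{proposition}\label{prop:bottom}
Let $E$ be $\nu_{b,1}$-semistable of slope zero, and put $c=c_b(E)$. Then $\ch_3^b(E)\leq C_0c^2$, for a constant $C_0>0$ depending only on $(X,H)$.
\end{proposition}

\begin{proof}
After twisting we may assume that $0\leq b<1$. By \eqref{eq:rankbound}, $c^2=\Delta+\rho^2$ is a positive integer, and $|2e_b|=|\rho|\leq c$.

We first bound the cohomology sheaves $V=\cH^{-1}(E)$ and $W=\cH^0(E)$. Let $T$ be the torsion of $W$, and let $T_1\subset T$ be the maximal subsheaf of dimension at most one. Let $G_i$ run over the Harder--Narasimhan factors of $V$ and of $W/T$, and let $F_j$ run over those of $T/T_1$. Then
\begin{equation}\label{eq:csum}
c=\sum_i|c_b(G_i)|+\sum_j\deg F_j .
\end{equation}
Since $V[1]$ is a subobject of $E$ and $W/T$ is a quotient, both $V$ and $W/T$ satisfy $2e_b\geq\rho$. Substituting $2e_b=(c_b^2-\Delta)/\rho$ for each $G_i$ gives
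\[
\sum_i\Big(\rho(G_i)+\frac{\Delta(G_i)}{\rho(G_i)}\Big)\leq\sum_i\frac{c_b(G_i)^2}{\rho(G_i)}\leq c^2 .
\]
Therefore $\sum_i\|G_i\|=O(c^2)$ and $e_b(W/T)\leq c^2/2$. Next let $T^+\subset T$ be the subsheaf built from $T_1$ and the $F_j$ of slope at least $b$. The sheaf $W/T^+$ is a quotient of $E$, so $e_b(W/T^+)\geq0$. Hence
\[
\sum_j\deg F_j\cdot\max\{0,b-\hmu(F_j)\}\leq e_b(W/T)\leq c^2/2 .
\]

A general $S\in|H|$ contains no associated point of $T_1$, $G_i$ or $F_j$. The derived restriction $E|_S$ is then an iterated extension of the ordinary restrictions of these sheaves, with a shift for the factors of $V$. Since $T_1|_S$ has finite support, Lemmas \ref{lem:torsionfree} and \ref{lem:torsion} give
\[
h^1(E|_S(t))=O(c^2)\qquad\text{for }|t|\leq2 .
\]

The object $\cO_X(2)$ has positive slope and $\cO_X(-2)[1]$ has negative slope. By (T2) and Serre duality,
\[
H^0(E(-2))=0,\qquad H^2(E(2))=\Hom(E,\cO_X(-2)[1])^\vee=0 .
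\]
Using the triangles $E(t-1)\to E(t)\to E|_S(t)$, we find
\[
\chi(E(-2))\leq h^2(E(-2))\leq\sum_{t=-1}^2h^1(E|_S(t))=O(c^2).
\]
On the other hand, Riemann--Roch gives
\[
\chi(E(-2))=\ch_3^b(E)+\ch_1(E)\cdot\mathrm{td}_2(X)+O(c).
\]
It remains to see that $\ch_1(E)=O(c^2)$ for a fixed norm on $H^2(X,\RR)$. By \eqref{eq:bogomolov} we have $\ch_1(G_i)=O(|c_0|+\sqrt{\Delta})=O(\|G_i\|)$. The class $\ch_1(T)$ is effective, so it is $O(c)$ by \eqref{eq:csum}.
\end{proof}

\begin{theorem}\label{thm:BG}
Put $Q=\Delta+\rho^2$. If $\alpha\geq1$ and $E$ is $\nu_{b,\alpha}$-semistable of slope zero, then
\[
\ch_3^b(E)-\frac{\alpha^2}{6}c_b(E)\leq C_0\,Q(E).
\]
\end{theorem}

\begin{proof}
We use induction on the positive integer $Q(E)$. Along the curve in (T3) we have $db/d\alpha=-\alpha\rho/c_b$. The derivative of the left-hand side along this curve is therefore
\[
\frac{\alpha^3\rho^2}{3c_b}-\frac{\alpha c_b}{3}=-\frac{\alpha\Delta}{3c_b}\leq0 .
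\]
So we may decrease $\alpha$ until it equals $1$, or until we reach a boundary point of the semistable locus. In the first case $Q=c_b^2$, and Proposition \ref{prop:bottom} applies.

In the second case take $A$ and $B$ as in (T3). For objects of slope zero, $Q=c_b^2-(\alpha^2-1)\rho^2$. By \eqref{eq:rankbound} we have $c_b(A)c_b(B)\geq\alpha^2|\rho(A)\rho(B)|$, so that $Q(A)+Q(B)\leq Q(E)$. The induction hypothesis applies to $A$ and $B$, and we add the two inequalities.
\end{proof}

\begin{corollary}\label{cor:twodim}
Let $F$ be $\hmu$-semistable of degree $\delta$ and slope $b$. Then $F$ is $\nu_{b,\alpha}$-semistable for $\alpha\geq\delta$, and
\[
\ch_3(F)\leq\delta b^2/2+\kappa_\delta,\qquad\text{where }\kappa_\delta=\delta^3/6+C_0\delta^2 .
\]
\end{corollary}

\begin{proof}
Suppose that $F$ has a semistable subobject $A$ of positive slope. If $A$ has rank zero then it is a subsheaf of $F$, contradicting $\hmu$-semistability. Otherwise \eqref{eq:rankbound} gives $c_b(A)>\alpha h\geq c_b(F)$, which is impossible. Now apply Theorem \ref{thm:BG} with $\alpha=\delta$, noting that $\ch_3^b(F)=\ch_3(F)-\delta b^2/2$.
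\end{proof}

\section{Sheaves on surfaces of large degree}\label{sec:surfaces}

In this section we find a two-dimensional class with non-zero invariant. We follow the strategy of \cite{FTS}, and the point is that the error term in Theorem \ref{thm:BG} does no harm. Put
\[
u_m=[\cO_X(m)]-[\cO_X(-m)]=(0,\,2mH,\,0,\,m^3h/3).
\]

\begin{proposition}\label{prop:classify}
For $m\gg0$, the $\hmu$-semistable sheaves of class $u_m$ are exactly the sheaves $L(m)|_D$, where $L\equiv0$ and $D\equiv2mH$ is an effective divisor. All of them are $\hmu$-stable.
\end{proposition}

\begin{proof}
A non-zero proper pure two-dimensional quotient of $\cO_D$ has the form $\cO_{D'}$, with $0<D'<D$. By the Hodge index theorem,
\[
\hmu(\cO_{D'})=-\frac{H\cdot D'^2}{2H^2\cdot D'}\geq-\frac{H^2\cdot D'}{2h}>-m=\hmu(\cO_D).
\]
So the sheaves in the statement are stable.

Conversely, let $F$ be $\hmu$-semistable of class $u_m$. By Corollary \ref{cor:twodim} it is $\nu_{0,\alpha}$-semistable for large $\alpha$. Whenever it is semistable and $\alpha\geq1$, Theorem \ref{thm:BG} gives $\alpha^2\geq m^2-12C_0hm$. Hence for large $m$ the semistable locus has a boundary point with $\alpha>m/2$. Let
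\[
0\to A\to F\to B\to0
\]
be the sequence given there by (T3). The sheaf $A$ has positive rank, since its invariants are not proportional to those of $F$. By \eqref{eq:rankbound}, $2\alpha\rho(A)\leq c_0(A)+c_0(B)=2mh$. So $A$ has rank one, $\alpha\leq m$, and
\[
c_0(A)=h(m+x),\qquad c_0(B)=h(m-x),\qquad |x|\leq m-\alpha .
\]
The number $a=h(m^2-\alpha^2)=hm^2-2e_0(A)$ is a non-negative integer. As $x^2\leq m^2-\alpha^2$, we have $Q(A)+Q(B)\leq4ha+2h^2$. Adding the inequalities of Theorem \ref{thm:BG} for $A$ and $B$ gives
\[
ma/3\leq C_0(4ha+2h^2).
\]
For large $m$ this forces $a=0$. Thus $\alpha=m$ and $x=0$.

Let $T$ be the torsion of $A$. The quotient $A/T$ has $e_0\geq m^2h/2$, so \eqref{eq:bogomolov} gives $c_0(A/T)\geq mh=c_0(A)$. Then $c_0(T)=0$, and $T=0$ by semistability. Applying \eqref{eq:hodge} to $A(-m)$, we get $A=L(m)\otimes\cI_Z$ with $L\equiv0$ and $Z$ finite.

The kernel $K=\cH^{-1}(B)$ of $A\to F$ has rank one. Since $K[1]$ is a subobject of $B$, we have $e_0(K)\geq m^2h/2$, and so $c_0(K)\leq-mh$. Therefore $A/K\subset F$ has the same degree as $F$, and the cokernel has dimension at most one. Being pure, $A/K$ agrees away from $Z$ with $L(m)|_D$ for an effective divisor $D$, and $D\equiv2mH$. Then $e_0(A/K)=0=e_0(F)$, so the cokernel has finite support.

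Thus $F$ and $L(m)|_D$ are isomorphic outside a finite set. The first is pure and the second has depth two at closed points of $D$, so the isomorphism extends to an injection $F\to L(m)|_D$. It is surjective because the two sheaves have the same class.
\end{proof}

\begin{theorem}\label{thm:surfaces}
For $m\gg0$, put $M=\chi(\cO_X(2m))$. Then $J(u_m)=(-1)^{M-1}\tau^2M\neq0$.
\end{theorem}

\begin{proof}
By Kodaira vanishing, the pairs $(L,D)$ of Proposition \ref{prop:classify} form $\tau^2$ copies of $\PP^{M-1}$. The sheaf $L(m)|_D$ determines $D$. It also determines $L$: if $L\equiv0$ is trivial on $D$, then $H^1(L(-D))=0$ shows that $L$ has a section, and so is trivial. We obtain a bijective morphism from these projective spaces to the moduli space.

We have $H^1(\cO_D)=0$, so the local-to-global spectral sequence gives
\[
\dim\Ext^1(\cO_D,\cO_D)\leq h^0(\cO_D(D))=M-1 .
\]
The moduli space is therefore smooth of dimension $M-1$, and its Euler characteristic is $\tau^2M$.
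\end{proof}

\section{The wall-crossing formula}\label{sec:wall}

In this section we relate rank one invariants of large genus to two-dimensional invariants. There are two steps, a decomposition of sheaves and an identity in the Hall algebra. Both take place among coherent sheaves, so that Theorem \ref{thm:JS} applies as it stands.

\begin{assumption}\label{ass:w}
Fix an integer $\delta\geq1$ and a real number $\kappa$. Let $w$ be a class of rank one with
\[
c_0(w)=\delta,\qquad e_0(w)=-\delta s,\qquad \ch_3(w)\geq\delta s^2/2+\kappa,
\]
where $s$ is sufficiently large in terms of $(X,H,\delta,\kappa)$. Implied constants in this section depend only on these four data.
\end{assumption}

\subsection{Decomposition}

For $R>0$, let $\cT_R$ consist of the zero sheaf and the pure two-dimensional sheaves all of whose Harder--Narasimhan slopes are at most $-R$. It is closed under subsheaves and extensions.

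\begin{lemma}\label{lem:gap}
Let $R$ be $s$ or $s/2$. Suppose that $w=[G]+[F]$, where $G$ is torsion-free, $F\in\cT_R$ and $\deg F\leq10\delta$. Then $\deg F\leq\delta s/R$.
\end{lemma}

\begin{proof}
By \eqref{eq:bogomolov} we have $-\delta s\leq(\delta-\deg F)^2/2h-R\deg F$. Hence $\deg F\leq\delta s/R+O(1/s)$, and both $\deg F$ and $\delta s/R$ are integers.
\end{proof}

\begin{definition}
A sheaf $E$ of rank one, with torsion subsheaf $T$, is \emph{admissible} if
\begin{enumerate}
\item $T\in\cT_s$;
\item $w-[E]$ is the class of an object of $\cT_s$;
\item $c_0(E/T)\geq0$, or equivalently $\deg T+\deg(w-[E])\leq\delta$.
\end{enumerate}
It is \emph{minimal} if, in addition, it has no admissible proper subsheaf with quotient in $\cT_s$.
\end{definition}

\begin{lemma}\label{lem:minimal}
Let $E$ be a sheaf of rank one satisfying (2). Then $E$ is admissible if and only if it has a minimal subsheaf $E'$ with $E/E'\in\cT_s$. In this case $E'$ is unique.
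\end{lemma}

\begin{proof}
Suppose that $E'$ exists, and let $T'$ be its torsion. Then $T/T'$ embeds in $E/E'$, and $E'/T'$ embeds in $E/T$. This gives (1) and (3).

Now let $E$ be admissible, and consider its admissible subsheaves with quotient in $\cT_s$. The quotients have degree at most $\delta$. If $E_1$ and $E_2$ are two such subsheaves, then $E/(E_1\cap E_2)$ embeds in $E/E_1\oplus E/E_2$, so it lies in $\cT_s$ and has degree at most $2\delta$. By Lemma \ref{lem:gap}, $E_1\cap E_2$ is admissible. Choose $E_1$ with $\deg E/E_1$ maximal. Then $E_1/(E_1\cap E_2)$ is a subsheaf of $E/E_2$ of degree zero, so it vanishes. Hence $E_1$ is contained in every $E_2$, and is the only minimal one.
\end{proof}

The next result is where the lower bound on $\ch_3(w)$ is used.

\begin{proposition}\label{prop:empty}
There is no minimal sheaf of class $w$.
\end{proposition}

\begin{proof}
Suppose that $E$ is one. By Lemma \ref{lem:gap}, it has no non-zero quotient in $\cT_s$ of degree at most $2\delta$. Among its quotients in $\cT_{s/2}$ of degree at most $2\delta$, including the zero quotient, choose one of maximal degree:
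\[
0\to E'\to E\to F\to0 .
\]
The Harder--Narasimhan factors $F_i$ of $F$ have degrees $\delta_i$ and slopes $-s_i$, with $s/2\leq s_i<s$. The torsion $T'$ of $E'$ lies in $\cT_s$ and has degree at most $\delta$. By Lemma \ref{lem:gap} and the maximality of $F$,
\begin{equation}\label{eq:noquotient}
E'\text{ has no non-zero quotient in }\cT_{s/2}\text{ of degree at most }5\delta .
\end{equation}

Put $x=c_0(E')=\delta-\sum_i\delta_i$, so that $|x|\leq\delta$, and put $d=\Delta(E')/2h$. Then
\begin{equation}\label{eq:d}
d=\frac{x^2}{2h}-e_0(E')=\frac{x^2}{2h}+xs+\sum_i\delta_i(s-s_i).
\end{equation}
We have $-\delta s\leq e_0(E')\leq(x-\deg T')^2/2h-s\deg T'$. For large $s$ it follows that $0\leq d\leq\delta s+O(1)$. Define
\[
b=-s/2,\qquad \ell=s/2+x/h,\qquad \alpha=\sqrt{\ell^2-2d/h}.
\]
Then $E'\in\cA_b$, with $c_b(E')=h\ell$ and $\nu_{b,\alpha}(E')=0$. For large $s$ we also have
\[
0\leq h(\ell-\alpha)\leq2d/\ell\leq5\delta .
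\]

We claim that $E'$ is $\nu_{b,\alpha}$-semistable. If not, it has a semistable subobject $A$ of positive slope. If $A$ had rank zero it would be a subsheaf of $T'$, and so have negative slope. Hence \eqref{eq:rankbound} gives $\alpha\rho(A)<c_b(A)\leq h\ell$, and $A$ has rank one. The quotient $B=E'/A$ has rank zero, with $c_b(B)<5\delta$ and $e_b(B)<0$.

If $K=\cH^{-1}(B)$ were non-zero, it would have rank one and $A/K$ would lie in $T'$. Then $c_b(K)>\alpha h-\delta>0$, contrary to the definition of $\cA_b$. So $B$ is a torsion sheaf. Divide it by its maximal subsheaf of dimension at most one, which preserves the inequality $e_b<0$, and take the last Harder--Narasimhan factor. This is a quotient of $E'$ forbidden by \eqref{eq:noquotient}, which proves the claim.

We may now apply Theorem \ref{thm:BG} to $E'$. We have
\[
\ch_3^b(E')=\ch_3(E')-\ell d+\frac{h\ell^3}{6}+O(d+1),\qquad
\frac{\alpha^2}{6}c_b(E')=\frac{h\ell^3}{6}-\frac{\ell d}{3},
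\]
and $Q(E')=O(d+1)$. Hence $\ch_3(E')\leq sd/3+O(d+1)$.

Consider the additive function $\xi=\ch_3+(s/2)e_0$, for which $\xi(w)\geq\kappa$. The last estimate and Corollary \ref{cor:twodim} give, for large $s$,
\[
\xi(E')\leq-\frac{sd}{7}+\frac{sx^2}{4h}+O(1),\qquad
\xi(F_i)\leq-\frac{\delta_is_i(s-s_i)}{2}+O(1).
\]
We add these, use $s_i\geq s/2$, and divide by $s$, to obtain
\begin{equation}\label{eq:final}
\frac d7+\frac14\sum_i\delta_i(s-s_i)\leq\frac{x^2}{4h}+O(1/s).
\end{equation}
Both terms on the left are non-negative, so both are bounded. By \eqref{eq:d}, $xs$ is bounded, and so the integer $x$ is zero. In particular $F\neq0$. Then \eqref{eq:d} shows that $d=-e_0(E')$ is a positive element of $\frac12\ZZ$, whereas \eqref{eq:final} gives $d=O(1/s)$. This is a contradiction.
\end{proof}

\subsection{The identity in the Hall algebra}

\begin{lemma}\label{lem:finite}
Call a class \emph{negative} if it is the class of a non-zero Gieseker semistable sheaf in $\cT_s$.
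\begin{enumerate}
\item A given class is a sum of negative classes in only finitely many ways.
\item There are only finitely many expressions $w=w_0+v_1+\dots+v_l$, where the $v_i$ are negative and $w_0$ is the class of a torsion-free sheaf with $c_0\geq0$.
\end{enumerate}
In particular the admissible sheaves form a bounded family.
\end{lemma}

\begin{proof}
We prove (2); the proof of (1) is the same with $w_0$ omitted. We have $\sum_i\deg v_i\leq\delta$. This leaves finitely many choices for $l$ and for the effective classes $\ch_1(v_i)$, and hence for $\ch_1(w_0)$. The numbers $e_0(v_i)$ and $e_0(w_0)$ are bounded above and have a fixed sum, so they take finitely many values. There are then finitely many possible curve classes for $w_0$, so $\ch_3(w_0)$ is bounded above. The $\ch_3(v_i)$ are bounded above by Corollary \ref{cor:twodim}. Again the sum is fixed, so finitely many Hilbert polynomials occur. Semistable sheaves with a given Hilbert polynomial are bounded \cite[Theorem 3.3.7]{HL}.
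\end{proof}

\begin{theorem}[Wall-crossing formula]\label{thm:wall}
Let $w$ satisfy Assumption \ref{ass:w}, and put $v=w-[\cO_X]$. Then
\[
J(w)=\tau\sum_{j\geq0}\pm\chi(v+j[\pt])\,J(v+j[\pt])\,I_{j,0}+\mathcal R .
\]
Here $\mathcal R$ is a finite $\QQ$-linear combination of products $J(w_0)J(v_1)\cdots J(v_l)$, where $l\geq1$, $w=w_0+\sum_iv_i$, and the $v_i$ are two-dimensional classes with $\deg v_i<\delta$ and $\sum_i\deg v_i\leq\delta$.
\end{theorem}

\begin{proof}
Let $\mathsf t$, $\mathsf f$ and $\mathsf m$ be the characteristic elements of $\cT_s$, of the torsion-free admissible sheaves, and of the minimal sheaves. The last set is constructible, because among admissible sheaves its complement is the image of a finite type stack of extensions. By Lemma \ref{lem:finite}, $\mathsf f$ and $\mathsf m$ have finitely many graded pieces. The element $\mathsf t$ is an invertible formal sum, and every graded piece of the products below is a finite sum.

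Let $u$ be the class of an object of $\cT_s$. In class $w-u$, both $\mathsf t*\mathsf f$ and $\mathsf m*\mathsf t$ are the characteristic element of the admissible sheaves. For the first product this is the uniqueness of the torsion subsheaf, and for the second it is Lemma \ref{lem:minimal}. Since $\mathsf t^{-1}$ is supported on such classes $u$, Proposition \ref{prop:empty} gives
\[
(\mathsf t*\mathsf f*\mathsf t^{-1})(w)=\mathsf m(w)=0 .
\]

By the Harder--Narasimhan filtration for Gieseker stability, $\mathsf t$ is an ordered product of factors $\exp(\sum\epsilon(u))$. There is one factor for each reduced Hilbert polynomial, and $u$ runs over negative classes. Torsion-free sheaves of rank one are stable, and their admissibility depends only on their class, so $\mathsf f$ is a sum of elements $\epsilon(w_0)$. Expanding the conjugation in commutators, we find
\[
\sum a(v_1,\dots,v_l)\,[\epsilon(v_1),[\dots,[\epsilon(v_l),\epsilon(w_0)]\dots]]=0 .
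\]
The sum is over the expressions in Lemma \ref{lem:finite}(2). The coefficients are rational, and equal $1$ when $l\leq1$.

Now apply $\Psi$. The term $l=0$ gives $J(w)$, and the terms with $l\geq1$ and all $\deg v_i<\delta$ give $\mathcal R$. In any other term we have $l=1$ and $\deg v_1=\delta$. Then $c_0(w_0)=0$ and $e_0(w_0)=-\delta s-e_0(v_1)\geq0$. By \eqref{eq:hodge}, $w_0=[\cO_X]-j[\pt]$ for some $j\geq0$. So $v_1=v+j[\pt]$ and $\chi(v_1,w_0)=-\chi(v_1)$, and we conclude by \eqref{eq:rankone}.
\end{proof}

\section{Non-vanishing}

In this section we prove Theorems \ref{A} and \ref{B}. For the Castelnuovo bound we choose $\delta$ so that the remainder $\mathcal R$ vanishes. For the spanning statement we choose it so that the remainder can be controlled.

\begin{notation}\label{not:twist}
A two-dimensional class $v$ is \emph{extremal} if $J(v)\neq0$ and $J(v+j[\pt])=0$ for all $j>0$. By Corollary \ref{cor:twodim}, any two-dimensional class with non-zero invariant can be made extremal without changing $\ch_1$ or $\ch_2$. For $v$ extremal of degree $\delta$, put
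\[
v(-k)=v\otimes\cO_X(-k),\qquad w_k=[\cO_X]+v(-k),\qquad s=k-\hmu(v).
\]
\end{notation}

The number $\ch_3(w_k)-\delta s^2/2$ is independent of $k$. So $w_k$ satisfies Assumption \ref{ass:w} for $k\gg0$, and Theorem \ref{thm:wall} reads
\begin{equation}\label{eq:main}
J(w_k)=\pm\tau\,\chi(v(-k))\,J(v)+\mathcal R,\qquad \chi(v(-k))=\delta k^2/2+O(k).
\end{equation}

\subsection{The Castelnuovo bound}

\begin{theorem}\label{thm:castelnuovo}
Let $\delta$ be the least degree of a two-dimensional class with non-zero invariant, which exists by Theorem \ref{thm:surfaces}. Let $v$ be extremal of degree $\delta$, and let $D$ be an effective divisor of class $\ch_1(v)$. Then Theorem \ref{B} holds with
\[
\beta_0=D^2/2-\ch_2(v),\qquad J=J(v),\qquad p(k)=\chi(v(-k)),
\]
\[
g(k)=1+\ch_3(v(-k))+D\cdot\beta_k-D^3/6 .
\]
\end{theorem}

We first prove the corresponding statement for Donaldson--Thomas invariants. For a curve class $\beta$ of degree $d=H\cdot\beta$, put
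\[
f(\beta)=\frac{d^2}{2\delta}-\frac{H\cdot D^2}{2\delta}\,d+D\cdot\beta .
\]

\begin{proposition}\label{prop:DT}
There is a constant $C_1\geq0$ such that $\ord_yP_\beta\geq-f(\beta)-C_1$ for all $\beta\neq0$. For $k\gg0$, the lowest term of $P_{\beta_k}$ is $\pm J\,p(k)\,y^{1-g(k)}$. Moreover $g(k)-f(\beta_k)$ is independent of $k$.
\end{proposition}

\begin{proof}
The class $w=e^D(1,0,-\beta,-\chi)$ has $c_0(w)=\delta$. Define $s$ by $\delta s=d-H\cdot D^2/2$. Then $e_0(w)=-\delta s$ and
\begin{equation}\label{eq:f}
\ch_3(w)-\frac{\delta s^2}{2}=-\chi-f(\beta)+\frac{D^3}{6}-\frac{(H\cdot D^2)^2}{8\delta}.
\end{equation}
By the choice of $\delta$, we have $\mathcal R=0$ in Theorem \ref{thm:wall}. If \eqref{eq:f} exceeds $\kappa_\delta$, then the sum over $j$ also vanishes, by Corollary \ref{cor:twodim}. So $I_{\chi,\beta}=0$ in this range once $d$ is large. There are finitely many effective classes of bounded degree, and the first claim follows.

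For $(\beta,\chi)=(\beta_k,1-g(k))$ we have $w=w_k$. Hence $I_{1-g(k),\beta_k}=\pm J\,p(k)$ by \eqref{eq:rankone} and \eqref{eq:main}. Decreasing $\chi$ replaces $w_k$ by $w_k+i[\pt]$ with $i>0$. This class satisfies Assumption \ref{ass:w} with the same $\kappa$ and $s$, and its invariant vanishes because $v$ is extremal. This proves the second claim, and the last follows from \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:castelnuovo}]
Take logarithms in Theorem \ref{thm:MNOP} and apply M\"obius inversion. This expresses $L_\beta-P_\beta$ as a $\QQ$-linear combination of products
\[
P_{\gamma_1}(y^r)\cdots P_{\gamma_a}(y^r),\qquad r(\gamma_1+\dots+\gamma_a)=\beta,\qquad ra\geq2 .
\]
Repeating each $\gamma_i$ exactly $r$ times writes $\beta$ as a sum of $l=ra$ non-zero effective classes. Their degrees $d_1,\dots,d_l$ satisfy
\[
d^2-\sum_id_i^2=\sum_id_i(d-d_i)\geq(l-1)d .
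\]
Since $f(\beta)-d^2/2\delta$ is linear in $\beta$, Proposition \ref{prop:DT} shows that the product has order at least $-f(\beta)+(l-1)d/2\delta-lC_1$. For $d\geq2\delta C_1$ we conclude that
\[
\ord_y(L_\beta-P_\beta)\geq-f(\beta)+\frac{d}{2\delta}-2C_1 .
\]
Thus $\ord_yL_\beta\geq-f(\beta)-C_1$ for large $d$. On effective classes $f(\beta)=d^2/2\delta+O(d)$, and only finitely many invariants of bounded degree are non-zero. This proves (1). The same estimate shows that $L_{\beta_k}$ and $P_{\beta_k}$ have the same lowest term for $k\gg0$, which proves (2).
\end{proof}

\subsection{Spanning the homology}

\begin{theorem}\label{thm:span}
For every non-zero $N\in H^2(X,\QQ)$ there are $g$ and $\beta$ with $n_{g,\beta}\neq0$ and $N\cdot\beta\neq0$.
\end{theorem}

\begin{proof}
Since $H^2(X,\cO_X)=0$, the ample cone is open in $H^2(X,\RR)$. By the hard Lefschetz theorem, the quadratic form $H\mapsto N\cdot H^2$ is not identically zero. So we may choose $H$ with $N\cdot H^2\neq0$.

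By Theorem \ref{thm:surfaces}, for a fixed large $m$ the classes $u_m(-k)$ have non-zero invariant, and $N\cdot\ch_2$ is unbounded on them. Hence there is a least integer $\delta$ such that $N\cdot\ch_2$ is unbounded on the two-dimensional classes of degree $\delta$ with non-zero invariant.

Given $M>0$, choose an extremal class $v$ of degree $\delta$ with $|N\cdot\ch_2(v)|>M$. The function $k\mapsto N\cdot\ch_2(v(-k))$ is affine, so its absolute value also exceeds $M$ for $k\gg0$. The first term on the right of \eqref{eq:main} is non-zero, so either $J(w_k)$ or a term of $\mathcal R$ is non-zero. In both cases we obtain an expression
\[
w_k=e^L(1,0,-\beta,-\chi)+v_1+\dots+v_l,\qquad 0\leq l\leq\delta,
\]
with $I_{\chi,\beta}\neq0$, $J(v_i)\neq0$ and $\deg v_i<\delta$. Comparing second Chern characters,
\[
N\cdot\beta=-N\cdot\ch_2(v(-k))+\frac{N\cdot L^2}{2}+\sum_iN\cdot\ch_2(v_i).
\]
The class $L\equiv\ch_1(v)-\sum_i\ch_1(v_i)$ lies in a finite set depending only on $\delta$, since its terms are effective of degree at most $\delta$. The numbers $N\cdot\ch_2(v_i)$ are bounded independently of $M$ and $k$, by the choice of $\delta$. Hence $N\cdot\beta\neq0$ if $M$ is large enough.

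Finally, $P_\beta\neq0$. By Theorem \ref{thm:MNOP}, $\beta$ is a sum of classes which carry non-zero Gopakumar--Vafa invariants, and $N$ is non-zero on at least one of them.
\end{proof}

\end{document}
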